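\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Rad}{\mathcal R}

\begin{document}
\small

\title{\bf On the characterization of the Euclidean ball by the surface area of its central sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
We prove that if $2\ls k\ls n-1$ and all $k$-dimensional central sections of a centrally symmetric convex body in $\R^n$ have the same surface area, then the body is a Euclidean ball. No smoothness or closeness to the ball is assumed. This settles, in every dimension and codimension, the case of the ball in Gardner's problem on perimeters of sections. The same result holds in hyperbolic and spherical space. We also show that every centrally symmetric body in a $C^2$-neighborhood of the ball is determined, with H\"older stability, among all centrally symmetric convex bodies. Finally, in dimension three we obtain the slicing inequality for surface area with its sharp constant in an explicit neighborhood of the ball.
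\end{abstract}

\section{Introduction}

The subject of this article is the following question. Let $K=-K$ be a convex body in $\R^n$, $n\gr 3$, and assume that
\begin{equation}\label{eq:question}
S(K\cap\xi^{\perp})=S(B_2^n\cap\xi^{\perp})\qquad\hbox{for all }\xi\in S^{n-1},
\end{equation}
where $S$ is surface area in the appropriate dimension and $B_2^n$ is the Euclidean unit ball. Must $K$ be equal to $B_2^n$? For $n=3$ the assumption says that all central plane sections of $K$ have perimeter $2\pi$. The question also makes sense for sections of any dimension $2\ls k\ls n-1$.

\smallskip

{\it Gardner's problem and its variants.} By the theorem of Funk and Minkowski, a centrally symmetric convex body is determined by the volumes of its central sections. By Aleksandrov's projection theorem, it is also determined by the surface areas of its projections; see \cite{Gardner} for both results. The proofs start by inverting a linear integral transform. The surface area of a section involves the radial function and its gradient in a nonlinear way that depends on the section, and this first step is not available.

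Gardner \cite[Problem~7.6]{Gardner} asked whether two centrally symmetric convex bodies in $\R^3$ must coincide if their central sections have equal perimeters; see also the survey \cite{RYZ}. Uniqueness is known within special classes. Howard, Nazarov, Ryabogin and Zvavitch \cite{HNRZ} treated $C^1$ star bodies of revolution. Fu and Howard \cite{FH} announced results on polyhedra, and Yaskin \cite{Yaskin} proved uniqueness within the class of polytopes in all dimensions. The case where one of the bodies is the ball was considered, for all $n$ and $k$, by Howard, Ryabogin, Rusu and Zvavitch \cite{HRRZ,Rusu}. They showed that an analytic one-parameter deformation of the ball which preserves the surface areas of the sections is constant. As far as we know, this infinitesimal statement is the strongest earlier result on \eqref{eq:question} for bodies without further symmetries.

There are also comparison problems for the same data. K\"onig and Koldobsky \cite{KK} showed that the Busemann--Petty problem for surface area has a negative answer when $n\gr 14$. Brazitikos and Liakopoulos \cite{BL}, whose discussion of Gardner's problem was our starting point, proved the slicing inequality
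\begin{equation}\label{eq:BL}
S(K)^{\frac{n-2}{n-1}}\ls A_n\max_{\xi\in S^{n-1}}S(K\cap\xi^{\perp})
\end{equation}
and asked about the best constant. Related estimates can be found in \cite{GKZ,Liakopoulos}.

\smallskip

{\it Main results.} We answer the question affirmatively for all $n$ and $k$.

\begin{theorem}\label{th:ball}
Let $2\ls k\ls n-1$ and let $K$ be a centrally symmetric convex body in $\R^n$. If $S(K\cap H)$ has the same value for all $k$-dimensional subspaces $H$, then $K$ is a Euclidean ball.
\end{theorem}

For the proof, in Section~3 we attach to $K$ a function $F_K$ on the set of orthonormal pairs, whose average over the pairs in $\xi^{\perp}$ is the normalized surface area of $K\cap\xi^{\perp}$. In Section~4 we evaluate one indefinite quadratic form $Q$ at $F_K-1$ in two ways. Convexity gives the identity
$$Q(F_K-1)=\int\Big(h_{K\cap{\rm span}\{x,v\}}(x)^{n-2}-1\Big)^2\,d\mu(x,v),$$
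where $h$ denotes the support function. On the other hand, $Q$ is non-positive on even functions whose averages over all hyperplanes vanish. Under \eqref{eq:question}, every central plane section of $K$ must therefore be the unit disc. The argument extends to the other spaces of constant curvature.

\begin{theorem}\label{th:forms}
Let $2\ls k\ls n-1$. Let $K$ be a convex body, symmetric about a point $o$, in the $n$-dimensional hyperbolic space or in the open $n$-dimensional hemisphere with center $o$. If all sections of $K$ by $k$-dimensional totally geodesic subspaces through $o$ have the same surface area, then $K$ is a geodesic ball.
\end{theorem}

In Section~5 we show that Gardner's question has an affirmative answer whenever one of the two bodies lies in a $C^2$-neighborhood of the ball. The other body is arbitrary. Below, $\rho_K$ is the radial function of $K$.

\begin{theorem}\label{th:near}
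For every $n\gr 3$ there exist $\varepsilon_n,C_n>0$ with the following property. Let $K$ and $D$ be centrally symmetric convex bodies in $\R^n$ such that $\|\rho_D-1\|_{C^2(S^{n-1})}\ls\varepsilon_n$ and
$$\varepsilon:=\max_{\xi\in S^{n-1}}\big|S(K\cap\xi^{\perp})-S(D\cap\xi^{\perp})\big|\ls\varepsilon_n.$$
Then
$$\|\rho_K-\rho_D\|_{\infty}\ls C_n\,\varepsilon^{\frac{1}{n^2-1}}.$$
In particular, if the central hyperplane sections of $K$ and $D$ have equal surface areas, then $K=D$.
\end{theorem}

Applying this in every $(k+1)$-dimensional subspace gives the corresponding statement for $k$-dimensional sections, with constants and exponent depending only on $k$.

In Section~6 we return to \eqref{eq:BL}. The same quadratic form yields the sharp constant in dimension three, under an explicit restriction on the body.

\begin{theorem}\label{th:slicing}
Let $K$ be a centrally symmetric convex body in $\R^3$ with $rB_2^3\subseteq K\subseteq\frac{13}{10}rB_2^3$ for some $r>0$. Then
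$$S(K)\ls\frac{1}{\pi}\max_{\xi\in S^2}S(K\cap\xi^{\perp})^2,$$
with equality if and only if $K$ is a Euclidean ball.
\end{theorem}

We do not know whether the restriction in Theorem~\ref{th:slicing} can be removed, or whether Theorem~\ref{th:ball} extends to the remaining quermassintegrals. Gardner's question for an arbitrary pair of bodies is not treated here.

\section{Notation and background information}

Throughout, $n\gr 3$ and
$$m=n-2.$$
The symbols $c_n,C_n$ stand for positive constants that depend only on $n$ and may vary between occurrences. We use $|\cdot|$ for the Euclidean norm and for volume, and set $\omega_k=|B_2^k|$. For $x\in S^{n-1}$, the set $S_x=S^{n-1}\cap x^{\perp}$ is a sphere of dimension $m$. On any sphere, $\sigma$ is the invariant probability measure, $\|\cdot\|_2$ is the norm of $L^2(\sigma)$, and $\nabla$ and $\Delta$ are the spherical gradient and Laplacian. Linear functions on $S^m$ satisfy $\Delta\ell=-m\ell$, and $m$ is the first non-zero eigenvalue of $-\Delta$. Hence every Lipschitz function $g$ on $S^m$ satisfies
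\begin{equation}\label{eq:poincare}
\int_{S^m}\Big(g^2-\frac1m|\nabla g|^2\Big)\,d\sigma\ls\Big(\int_{S^m}g\,d\sigma\Big)^2.
\end{equation}

Let $K$ be a convex body with $0\in{\rm int}(K)$. We denote by $h_K$, $\rho_K$ and $\|\cdot\|_K$ its support function, radial function and Minkowski functional. Central symmetry always means $K=-K$. The function $\rho_K$ is Lipschitz on $S^{n-1}$. We put $p_K=\nabla\log\rho_K$, with the value $0$ on the null set where the gradient does not exist. Then
\begin{equation}\label{eq:area}
\frac{S(K)}{S(B_2^n)}=\int_{S^{n-1}}\rho_K^{n-1}\sqrt{1+|p_K|^2}\,d\sigma .
\end{equation}
The tangent hyperplane at $\rho_K(x)x$ has distance $\rho_K/\sqrt{1+|p_K|^2}$ from the origin. Thus, if $rB_2^n\subseteq K\subseteq RB_2^n$, then
\begin{equation}\label{eq:slope}
\frac{\rho_K}{\sqrt{1+|p_K|^2}}\gr r\qquad\hbox{and}\qquad |p_K|^2\ls\frac{R^2}{r^2}-1.
\end{equation}
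Surface area is monotone and continuous on compact convex sets, provided that a set contained in a hyperplane is assigned twice its volume in that hyperplane. We shall work with the normalized function
$$s_K(\xi)=\frac{S(K\cap\xi^{\perp})}{S(B_2^{n-1})},\qquad\xi\in S^{n-1}.$$

The spherical Radon transform is $\Rad\nu(x)=\int_{S_x}\nu\,d\sigma$. It multiplies spherical harmonics of even degree $l$ by a number $\lambda_l$ with
\begin{equation}\label{eq:funk}
|\lambda_l|\gr c_n(1+l)^{-m/2};
\end{equation}
see \cite[Section~3.4]{Groemer}. Consequently, every even function in $L^2(S^{n-1})$ is an $L^2$-limit of functions $\Rad\nu$ with $\nu$ continuous.

For a Euclidean space $E$ of dimension at least two, $V(E)$ is the set of orthonormal pairs $(x,v)$ in $E$, and $\mu$ is its $O(E)$-invariant probability measure. We write $V=V(\R^n)$. A pair $(x,v)$ determines the great circle $x(s)=x\cos s+v\sin s$, and $\mu$ is invariant under $(x,v)\mapsto(x(s),x'(s))$. So the integral of a function $F$ over $V(E)$ is the average of its means
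$$\frac1{2\pi}\int_0^{2\pi}F(x(s),x'(s))\,ds$$
along the great circles of $E$. For a bounded Borel function $F$ on $V$ we define
$$\overline F(x)=\int_{S_x}F(x,v)\,d\sigma(v)\qquad\hbox{and}\qquad TF(\xi)=\int_{V(\xi^{\perp})}F\,d\mu .$$

General references are \cite{Gardner,Schneider} for convex bodies and \cite{Santalo} for integral geometry.

\section{Integral formulas for the surface area of sections}

In this section we express $s_K$ through the transform $T$. For $q\gr 1$ and $t\in\R$ set
\begin{equation}\label{eq:Phi}
\Phi_q(t)=\frac q2\int_{-\pi/2}^{\pi/2}|t\cos\gamma-\sin\gamma|\cos^{q-1}\gamma\,d\gamma
=\frac q2\int_{\R}\frac{|t-\tau|}{(1+\tau^2)^{(q+2)/2}}\,d\tau .
\end{equation}
The second expression shows that $\Phi_q$ is even and smooth, with $\Phi_q(0)=1$ and $\Phi_q''(t)=q(1+t^2)^{-(q+2)/2}$. It follows that
\begin{equation}\label{eq:legendre}
\Phi_q(t)-t\Phi_q'(t)=(1+t^2)^{-q/2},
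\end{equation}
since the two sides have the same derivative and agree at $0$.

\begin{lemma}\label{lem:Phi}
For every $y\in\R^m$,
\begin{equation}\label{eq:mean}
\int_{S^{m-1}}\Phi_m(\langle y,v\rangle)\,d\sigma(v)=\sqrt{1+|y|^2}.
\end{equation}
For every $q\gr 1$ and $t\in\R$,
\begin{equation}\label{eq:double}
\Phi_q(t)^2-t\int_0^t\Phi_q'(\tau)^2\,d\tau=\Phi_{2q}(t).
\end{equation}
\end{lemma}

\begin{proof}
The map $(v,\gamma)\mapsto(v\cos\gamma,\sin\gamma)$ sends $\cos^{m-1}\gamma\,d\gamma\,d\sigma(v)$ to a multiple of the invariant measure on $S^m$. By \eqref{eq:Phi}, the left-hand side of \eqref{eq:mean} is therefore a constant multiple of the length of the vector $(y,-1)$. Taking $y=0$ shows that the constant is $1$.

Let $U$ be the left-hand side of \eqref{eq:double}. Differentiating and using \eqref{eq:legendre}, we get
$$U-tU'=(\Phi_q-t\Phi_q')^2=(1+t^2)^{-q}=\Phi_{2q}-t\Phi_{2q}'.$$
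Thus the smooth function $U-\Phi_{2q}$ is a multiple of $t$. It is even, so it vanishes.
\end{proof}

The next lemma is a weighted form of Crofton's formula. It is the step at which convexity is essential for Theorem~\ref{th:ball}.

\begin{lemma}\label{lem:crofton}
Let $C$ be a planar convex body with $0\in{\rm int}(C)$, and regard $\rho=\rho_C$ and $h_C$ as functions of the polar angle. For every $q\gr 1$,
$$\int_0^{2\pi}\rho^q\,\Phi_q(\rho'/\rho)\,ds=\int_0^{2\pi}h_C^q\,d\theta .$$
\end{lemma}

\begin{proof}
Describe a line by the polar coordinates $(t,\theta)$ of its point nearest to the origin. The line meets $C$ exactly when $t\ls h_C(\theta)$. Hence the right-hand side is the integral of $qt^{q-1}$, with respect to the invariant measure $dt\,d\theta$, over the lines that meet $C$.

Almost every such line crosses the boundary of $C$ exactly twice. If $l$ is the arclength parameter of a crossing point and $\beta$ is the crossing angle, then $dt\,d\theta=|\sin\beta|\,d\beta\,dl$; see \cite[Chapter~3]{Santalo}. At the boundary point with polar angle $s$, measure directions from the perpendicular to the radius. The tangent has angle $\alpha\in(-\pi/2,\pi/2)$, where $\tan\alpha=\rho'/\rho$, and $dl=\rho\,ds/\cos\alpha$. The line with angle $\gamma\in(-\pi/2,\pi/2)$ has $t=\rho\cos\gamma$. Therefore,
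$$\int_0^{2\pi}h_C^q\,d\theta=\frac q2\int_0^{2\pi}\rho^q\int_{-\pi/2}^{\pi/2}\frac{|\sin(\gamma-\alpha)|}{\cos\alpha}\cos^{q-1}\gamma\,d\gamma\,ds=\int_0^{2\pi}\rho^q\,\Phi_q(\tan\alpha)\,ds,$$
as claimed.
\end{proof}

For a convex body $K$ in $\R^n$ with $0\in{\rm int}(K)$ we define two functions on $V$:
$$F_K(x,v)=\rho_K(x)^m\,\Phi_m(\langle p_K(x),v\rangle)\qquad\hbox{and}\qquad\psi_K(x,v)=h_{K\cap{\rm span}\{x,v\}}(x).$$
Note that $\psi_K$ is positive and continuous.

\begin{proposition}\label{prop:formulas}
For every $q\gr 1$,
\begin{equation}\label{eq:moments}
\int_V\rho_K(x)^q\,\Phi_q(\langle p_K(x),v\rangle)\,d\mu=\int_V\psi_K^q\,d\mu .
\end{equation}
Moreover, $s_K=T(\psi_K^m)$ everywhere and $s_K=TF_K$ almost everywhere on $S^{n-1}$.
\end{proposition}

\begin{proof}
For almost every great circle, $\rho_K$ is differentiable at almost all of its points. Along such a circle the two integrands in \eqref{eq:moments} have the same mean, by Lemma~\ref{lem:crofton}. This proves \eqref{eq:moments}, in any dimension at least two.

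Now let $C=K\cap\xi^{\perp}$, a body of dimension $m+1$. Applying \eqref{eq:area}, \eqref{eq:mean} and \eqref{eq:moments} inside $\xi^{\perp}$, we get
$$s_K(\xi)=\int_{V(\xi^{\perp})}\rho_C(x)^m\,\Phi_m(\langle p_C(x),v\rangle)\,d\mu=\int_{V(\xi^{\perp})}\psi_K^m\,d\mu .$$
By Fubini's theorem, for almost every $\xi$ the function $\rho_K$ is differentiable at almost every point of $S_{\xi}$. For these $\xi$ the middle integral is $TF_K(\xi)$.
\end{proof}

\section{A quadratic form and an affirmative answer to the problem}

Call a bounded Borel function $F$ on $V$ {\it admissible} if $F(x,\cdot)$ is Lipschitz on $S_x$, uniformly in $x$. No regularity in $x$ is required, so $F_K$ is admissible. For admissible $F$ and $G$ we set
$$Q_x(F,G)=\int_{S_x}\Big(FG-\frac1m\langle\nabla_vF,\nabla_vG\rangle\Big)\,d\sigma(v),\qquad Q(F,G)=\int_{S^{n-1}}Q_x(F,G)\,d\sigma(x),$$
where $\nabla_v$ is the gradient on $S_x$. We abbreviate $Q_x(F)=Q_x(F,F)$ and $Q(F)=Q(F,F)$.

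Suppose that $F(x,v)=\phi(t)$, where $t=\langle p,v\rangle$, $p\in x^{\perp}$ and $\phi$ is smooth. Put $\Psi(t)=\int_0^t\phi'(\tau)^2d\tau$. Then $|\nabla_vF|^2=\langle\nabla_v\Psi(t),\nabla_vt\rangle$. Since $\Delta_vt=-mt$, integration by parts gives
\begin{equation}\label{eq:ridge}
Q_x(F)=\int_{S_x}\Big(\phi(t)^2-t\int_0^t\phi'(\tau)^2\,d\tau\Big)\,d\sigma(v).
\end{equation}

\begin{theorem}\label{th:identity}
Let $K$ be a convex body in $\R^n$ with $0\in{\rm int}(K)$. For every $a\in\R$,
$$Q(F_K-a)=\int_V(\psi_K^m-a)^2\,d\mu .$$
\end{theorem}

\begin{proof}
By \eqref{eq:ridge}, \eqref{eq:double} and \eqref{eq:moments} with $q=2m$,
$$Q(F_K)=\int_V\rho_K(x)^{2m}\,\Phi_{2m}(\langle p_K(x),v\rangle)\,d\mu=\int_V\psi_K^{2m}\,d\mu .$$
By \eqref{eq:moments} with $q=m$, we have $Q(F_K,1)=\int_VF_K\,d\mu=\int_V\psi_K^m\,d\mu$. Finally, $Q(1)=1$. Expanding $Q(F_K-a)$ gives the result.
\end{proof}

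The upper bound for $Q$ does not involve convexity.

\begin{theorem}\label{th:index}
Let $F$ be admissible. For every continuous function $\nu$ on $S^{n-1}$,
\begin{equation}\label{eq:index}
Q(F)\ls\|\overline F-\Rad\nu\|_2^2+2\int_{S^{n-1}}\nu\,TF\,d\sigma .
\end{equation}
In particular, if $\overline F$ is even and $TF=0$ almost everywhere, then $Q(F)\ls 0$.
\end{theorem}

\begin{proof}
Let $\kappa=\int_{S^m}|v_1|\,d\sigma(v)$ and consider the admissible function
$$Z(x,v)=\frac1{\kappa}\int_{S_x}|\langle v,\xi\rangle|\,\nu(\xi)\,d\sigma(\xi).$$
Averaging over $v$, we see that $\overline Z=\Rad\nu$. We shall compute $Q(F,Z)$ and $Q(Z)$.

Fix $x$ and $\xi\in S_x$. On each of the two hemispheres of $S_x$ bounded by $\xi^{\perp}$, the function $\ell(v)=|\langle v,\xi\rangle|$ satisfies $\Delta\ell=-m\ell$ and has outer normal derivative $-1$. By Green's formula, only the boundary terms contribute to $Q_x(F,\ell)$, and
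$$Q_x(F,\ell)=\kappa\int_{S_x\cap\xi^{\perp}}F(x,v)\,d\sigma(v).$$
The value of the constant is found by taking $F=1$. We multiply by $\nu(\xi)/\kappa$ and integrate over $\xi\in S_x$ and $x\in S^{n-1}$. On the right we obtain the integral of $\nu(\xi)F(x,v)$ with respect to the invariant probability measure on orthonormal triples $(x,v,\xi)$. Thus, for every admissible $F$,
\begin{equation}\label{eq:pairing}
Q(F,Z)=\int_{S^{n-1}}\nu\,TF\,d\sigma .
\end{equation}

Next, let $x(s)$, $0\ls s<2\pi$, be a great circle spanning the plane $E$. The points of $S_{x(s)}$ are $\xi=tx'(s)+y$, where $(t,y)$ lies in the unit sphere of $\R\oplus E^{\perp}$. The vector $\partial_s\xi=-tx(s)$ is orthogonal to $S_{x(s)}$, so the map $(s,t,y)\mapsto\xi$ has Jacobian $|t|=|\langle x'(s),\xi\rangle|$. Every $\xi\in S^{n-1}\setminus E^{\perp}$ has exactly two preimages. It follows that the mean of $Z$ along the circle is a fixed multiple of $\int\nu\,d\sigma$, and the case $\nu=1$ shows that the multiple is $1$. Hence $TZ$ is the constant $\int\nu\,d\sigma$, and \eqref{eq:pairing} gives
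$$Q(Z)=\Big(\int_{S^{n-1}}\nu\,d\sigma\Big)^2\gr 0.$$

Finally, \eqref{eq:poincare}, applied on each $S_x$, shows that $Q(F-Z)\ls\|\overline F-\Rad\nu\|_2^2$. Since
$$Q(F)=Q(F-Z)+2Q(F,Z)-Q(Z),$$
we obtain \eqref{eq:index}. If $\overline F$ is even, we may choose $\nu$ so that $\|\overline F-\Rad\nu\|_2$ is arbitrarily small, which proves the last assertion.
\end{proof}

\begin{remark}\rm
Theorem~\ref{th:index} has several antecedents. The functions $Z$ are Busemann's projective metrics \cite{Busemann}, here with a signed density. On support functions, $Q_x$ is a normalized mixed volume and \eqref{eq:poincare} is Minkowski's quadratic inequality. For $n=3$ and smooth even data, the last assertion of the theorem also follows from the Mukhometov--Pestov energy identity for the geodesic ray transform; see \cite{PSU}. The step of subtracting $Z$ to remove the positive direction of $Q_x$ parallels Buchdahl's proof of a Hodge index inequality on complex surfaces \cite{Buchdahl}.
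\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:ball}]
First let $k=n-1$, so that $s_K$ is a constant $a>0$. By Proposition~\ref{prop:formulas}, $T(F_K-a)=0$ almost everywhere. Since $K=-K$, the function $\overline{F_K}$ is even. Theorems~\ref{th:identity} and~\ref{th:index} give
$$\int_V(\psi_K^m-a)^2\,d\mu=Q(F_K-a)\ls 0.$$
By continuity, $\psi_K\equiv a^{1/m}$. So every two-dimensional central section of $K$ has constant support function $a^{1/m}$, and $K=a^{1/m}B_2^n$.

For general $k$, the case just proved shows that every $(k+1)$-dimensional central section of $K$ is a ball centered at the origin. Its radius is determined by the common surface area, and hence $\rho_K$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:forms}]
As above, it is enough to consider $k=n-1$. In polar coordinates at $o$ the metric is $dr^2+{\rm sn}^2(r)\,g_0$, where $g_0$ is the metric of $S^{n-1}$ and ${\rm sn}$ stands for $\sinh$ or $\sin$. In the projective model centered at $o$, the set $K$ is a Euclidean convex body, so its boundary is a Lipschitz graph $r=r(x)$. Put
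$$\rho_K={\rm sn}(r)\qquad\hbox{and}\qquad p_K=\nabla r/{\rm sn}(r).$$
The induced metric on the boundary is $\rho_K^2(g_0+p_K\otimes p_K)$. Hence \eqref{eq:area}, with the same Euclidean normalizing constant, holds for $K$ and its sections.

For a two-dimensional section $C$, describe a geodesic by the polar coordinates $(t,\theta)$ of its point nearest to $o$. It meets $C$ exactly when $t\ls d_C(\theta)$, where $\tanh d_C$, respectively $\tan d_C$, is the support function of $C$ in the projective model. The invariant measure on geodesics is $d({\rm sn}\,t)\,d\theta=|\sin\beta|\,d\beta\,dl$; see \cite[Chapters~17 and~18]{Santalo}. In the notation of Lemma~\ref{lem:crofton} we now have $\tan\alpha=r'/{\rm sn}(r)$ and $dl={\rm sn}(r)\,ds/\cos\alpha$, and the law of sines gives ${\rm sn}\,t={\rm sn}(r)\cos\gamma$. Integrating $q\,{\rm sn}^{q-1}t$ as in that lemma, we get
$$\int_0^{2\pi}{\rm sn}^q(r)\,\Phi_q\big(r'/{\rm sn}(r)\big)\,ds=\int_0^{2\pi}{\rm sn}^q(d_C)\,d\theta .$$
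Therefore Proposition~\ref{prop:formulas} and Theorem~\ref{th:identity} hold with $\psi_K$ defined by ${\rm sn}(d_C)$ in place of $h_C$. Theorem~\ref{th:index} again forces $\psi_K$ to be constant, and so $K$ is a ball centered at $o$.
\end{proof}

\section{Bodies close to the Euclidean ball}

The proof of Theorem~\ref{th:near} needs two lemmas. The first shows that $K$ must be close to the ball. Some care is required, because a flat disc has constant surface area of sections in all directions but one.

\begin{lemma}\label{lem:compact}
Let $K_j$ be centrally symmetric convex bodies in $\R^n$. If $s_{K_j}\to 1$ uniformly, then $K_j\to B_2^n$ in the Hausdorff metric.
\end{lemma}

\begin{proof}
By John's theorem there are ellipsoids ${\cal E}_j$ with ${\cal E}_j\subseteq K_j\subseteq\sqrt n\,{\cal E}_j$. After rotating $K_j$, we may assume that the semi-axes $a_1\ls\cdots\ls a_n$ of ${\cal E}_j$ lie along $e_1,\ldots,e_n$. Comparison with a box shows that, up to factors depending on $n$, the numbers $s_{K_j}(e_1)$ and $s_{K_j}(e_n)$ are equal to $a_3\cdots a_n$ and $a_2\cdots a_{n-1}$ respectively. Hence $c\ls a_2\ls a_n\ls C_n$ for large $j$, where $c=c_n>0$. In particular, the sequence is bounded, and it suffices to identify the limit $K_{\infty}$ of a convergent subsequence. If $K_{\infty}$ has interior points, then $s_{K_{\infty}}\equiv 1$, and $K_{\infty}=B_2^n$ by Theorem~\ref{th:ball}.

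Otherwise $a_1\to 0$, and $K_{\infty}$ is an $(n-1)$-dimensional body in $e_1^{\perp}$. Let $P$ be the orthogonal projection onto $e_1^{\perp}$. For $\xi\in S_{e_1}$ we have $P(K_j\cap\xi^{\perp})=P(K_j)\cap\xi^{\perp}$, and so $K_j\cap\xi^{\perp}\to K_{\infty}\cap\xi^{\perp}$. Therefore $2|K_{\infty}\cap\xi^{\perp}|=S(B_2^{m+1})=2\pi\omega_{m-1}$. By the Funk--Minkowski theorem, $K_{\infty}$ is a ball in $e_1^{\perp}$. Its radius $R$ satisfies
\begin{equation}\label{eq:flat}
1=\frac{\omega_mR^m}{\pi\omega_{m-1}}=\frac1{2\pi}\int_0^{2\pi}|R\cos\theta|^m\,d\theta .
\end{equation}

Fix $0<R'<R$. For large $j$, the sphere $R'S_{e_1}$ lies in the relative interior of $P(K_j)$. On this sphere, the $e_1$-coordinate of the midpoint of the chord $K_j\cap(y+\R e_1)$ is a continuous odd function of $y$. It has a zero on every great circle. Thus, for every two-dimensional subspace $E\subseteq e_1^{\perp}$, the section $K_j\cap E$ contains two opposite points of norm $R'$. It also contains the centered disc of radius $c$. Since $s_{K_j}=T(\psi_{K_j}^m)$, we get
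$$s_{K_j}(e_1)\gr\frac1{2\pi}\int_0^{2\pi}\max\{R'|\cos\theta|,c\}^m\,d\theta .$$
By \eqref{eq:flat}, the right-hand side exceeds $1$ if $R'$ is close enough to $R$. This contradicts $s_{K_j}(e_1)\to 1$.
\end{proof}

The second lemma is a local substitute for Theorem~\ref{th:identity} that is stable under perturbation.

\begin{lemma}\label{lem:coercive}
There exist absolute constants $c_0,\delta_0>0$ such that every $2\pi$-periodic Lipschitz function $w$ with $w''\ls 1+\delta_0$ in the sense of distributions satisfies
$$\int_0^{2\pi}\Big(w^2+w(w')^2-\frac1{12}(w')^4\Big)\,ds\gr c_0\int_0^{2\pi}\big(w^2+(w')^4\big)\,ds .$$
\end{lemma}

\begin{proof}
By convolution we may assume that $w$ is smooth. Write $u=(w')^2$. Integration by parts gives $\int w^2w''=-2\int wu$, $\int wuw''=-\frac13\int u^2$ and $\int u^2w''=0$. Hence
$$\int\Big(w-\frac{5u}{12}\Big)^2(1-w'')=\int\Big(w^2+\frac76wu-\frac5{48}u^2\Big),$$
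and therefore
$$\int\Big(w^2+wu-\frac{u^2}{12}\Big)=\int\Big[\frac18\Big(w-\frac u{12}\Big)^2+\frac{u^2}{144}\Big]+\frac78\int\Big(w-\frac{5u}{12}\Big)^2(1-w'').$$
The expression in square brackets is a positive definite quadratic form in $(w,u)$. The last term is at least $-2\delta_0\int(w^2+u^2)$. The claim follows if $\delta_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:near}]
Set $f=\log\rho_D$ and $w=\log\rho_K-f$. Let $0<\delta\ls\min\{\delta_0,1\}$ be a number depending only on $n$, to be chosen below. Along a great circle, convexity of $K$ gives $(1/\rho_K)''+1/\rho_K\gr 0$, that is, $(f+w)''\ls 1+((f+w)')^2$. We also have $\|s_K-1\|_{\infty}\ls C_n\varepsilon_n$. By Lemma~\ref{lem:compact} and \eqref{eq:slope}, we can choose $\varepsilon_n\ls 1$ so small that
\begin{equation}\label{eq:small}
|f|,\ |\nabla f|,\ |\nabla^2f|,\ |w|,\ |\nabla w|\ls\delta,\qquad\hbox{and}\qquad w''\ls 1+\delta\ \hbox{ on every great circle.}
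\end{equation}
We shall estimate the quantity
$$J=\int_{S^{n-1}}\big(w^2+|\nabla w|^4\big)\,d\sigma .$$

We first remove from $F_K-F_D$ the term that is linear in $\nabla w$. Write $\Phi=\Phi_m$, $\dot f=\langle\nabla f,v\rangle$, $\ddot f=\nabla^2f(v,v)$ and $\dot w=\langle\nabla w,v\rangle$. Define the admissible function
$$F=(e^{mw}-1)A+B\,\dot w^2,$$
where
$$A=e^{mf}\Big(\Phi(\dot f)-\dot f\,\Phi'(\dot f)-\frac1m\ddot f\,\Phi''(\dot f)\Big),\qquad B=e^{m(f+w)}\int_0^1(1-t)\,\Phi''(\dot f+t\dot w)\,dt .$$
By Taylor's formula, along almost every great circle we have
$$F_K-F_D-F=\frac{d}{ds}\Big(\frac1m(e^{mw}-1)\,e^{mf}\,\Phi'(\dot f)\Big).$$
The right-hand side has mean zero along the circle, so $TF=s_K-s_D$ almost everywhere.

Next we bound $Q(F)$ from below. Put $G=w+\frac12\dot w^2$. By \eqref{eq:small}, the quantities $|A-1|$, $|B-m/2|$, $|\nabla_vA|$ and $|\nabla_vB|$ are at most $C_n\delta$. Hence
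\begin{equation}\label{eq:error}
|F-mG|+|\nabla_v(F-mG)|\ls C_n\delta\big(|w|+|\nabla w|^2\big),
\end{equation}
and so $|Q(F)-m^2Q(G)|\ls C_n\delta J$. Formula \eqref{eq:ridge} with $\phi(t)=w(x)+t^2/2$, followed by Lemma~\ref{lem:coercive} on each great circle, gives
$$Q(G)=\int_V\Big(w^2+w\dot w^2-\frac1{12}\dot w^4\Big)\,d\mu\gr c_0\int_V(w^2+\dot w^4)\,d\mu\gr c_nJ.$$

For the upper bound, let
$$\Gamma=\overline G=w+\frac{|\nabla w|^2}{2(n-1)}.$$
This function is even, and $\|\overline F-m\Gamma\|_2^2\ls C_n\delta^2J$ by \eqref{eq:error}. Apply \eqref{eq:index} with $m\nu$ in place of $\nu$, and fix $\delta$ so small that the terms $C_n\delta J$ and $C_n\delta^2J$ are absorbed by the lower bound. For every continuous $\nu$ we get
\begin{equation}\label{eq:J}
J\ls C_n\big(\|\Gamma-\Rad\nu\|_2^2+\varepsilon\|\nu\|_2\big).
\end{equation}
If $\varepsilon=0$, we let $\Rad\nu\to\Gamma$ and obtain $J=0$, that is, $K=D$.

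Suppose now that $\varepsilon>0$. For $\Lambda\gr 1$, let $\Pi$ be the orthogonal projection onto the spherical harmonics of degree at most $\Lambda$. By \eqref{eq:funk} there is an even polynomial $\nu$ with $\Rad\nu=\Pi\Gamma$ and $\|\nu\|_2\ls C_n\Lambda^{m/2}$. It remains to estimate $\|\Gamma-\Pi\Gamma\|_2$.

Averaging the last inequality of \eqref{eq:small} over great circles gives $\Delta w\ls 2(n-1)$ in the sense of distributions. Since $\Delta w$ has integral zero, it is a measure of total variation at most $C_n$. For $0<\tau\ls 1$, let $w_{\tau}$ be the mollification of $w$ at scale $\tau$ obtained by averaging over rotations. Then $\|w-w_{\tau}\|_{\infty}\ls\tau$, $|\nabla w_{\tau}|\ls 1$ and $|\nabla^2w_{\tau}|\ls C_n/\tau$, and $\Delta w_{\tau}$ also has total variation at most $C_n$. Consequently,
$$\|\nabla(w-w_{\tau})\|_2^2=-\int(w-w_{\tau})\,\Delta(w-w_{\tau})\ls C_n\tau .$$
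If $\Gamma_{\tau}$ is formed from $w_{\tau}$ as $\Gamma$ is from $w$, then $\|\Gamma-\Gamma_{\tau}\|_2^2\ls C_n\tau$ and $\|\Gamma_{\tau}-\Pi\Gamma_{\tau}\|_2\ls\|\nabla\Gamma_{\tau}\|_2/\Lambda\ls C_n/(\tau\Lambda)$. Taking $\tau=\Lambda^{-1/2}$, we find that $\|\Gamma-\Pi\Gamma\|_2^2\ls C_n\Lambda^{-1/2}$. With $\Lambda=\varepsilon^{-2/(n-1)}$, inequality \eqref{eq:J} becomes
$$J\ls C_n\big(\Lambda^{-1/2}+\varepsilon\Lambda^{m/2}\big)\ls C_n\,\varepsilon^{\frac1{n-1}}.$$
Since $w$ is $1$-Lipschitz and bounded by $1$, we have $\|w\|_{\infty}^{n+1}\ls C_n\|w\|_2^2\ls C_nJ$. The theorem follows.
\end{proof}

\section{The slicing inequality in dimension three}

In this section $n=3$, so that $2\pi s_K(\xi)$ is the perimeter of $K\cap\xi^{\perp}$. We need a one-sided bound for the Laplacian of $s_K$.

\begin{lemma}\label{lem:laplacian}
Let $K$ be a convex body with $B_2^3\subseteq K\subseteq RB_2^3$, such that $\|\cdot\|_K$ is smooth away from the origin. Then $\Delta s_K\ls(3R^2-2)\,s_K$.
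\end{lemma}

\begin{proof}
Fix $\xi\in S^2$ and let $y(s)$ be an arclength parametrization of $S_{\xi}$. All integrals in this proof are with respect to $ds/2\pi$. For a unit vector $e\in\xi^{\perp}$, consider the plane $\{z+\tau\langle e,z\rangle\xi:z\in\xi^{\perp}\}$. Its normal moves along a great circle through the angle $\arctan\tau=\tau+O(\tau^3)$. So $\Delta s_K(\xi)$ is obtained by differentiating the normalized perimeter of the section twice at $\tau=0$, and summing over $e$ in an orthonormal basis of $\xi^{\perp}$.

Put $N_{\tau}=\|y+\tau\langle e,y\rangle\xi\|_K$ and $z_{\tau}=y/N_{\tau}$. The normalized perimeter is
$$\int\sqrt{|z_{\tau}'|^2+\tau^2\langle e,z_{\tau}'\rangle^2}=\int|z_{\tau}'|+\frac{\tau^2}{2}\int\frac{\langle e,z_0'\rangle^2}{|z_0'|}+O(\tau^3).$$
The second term contributes $s_K(\xi)$ to the Laplacian. The first is $L(N_{\tau})$, where $L(N)=\int W/N^2$ and $W=\sqrt{N^2+(N')^2}$. The derivative of $L$ at $N$ in the direction $\eta$ is $-\int(N+N'')\eta/W^3$. Since $L$ is homogeneous of degree $-1$, this gives
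\begin{equation}\label{eq:euler}
L(N)=\int\frac{N(N+N'')}{W^3}.
\end{equation}
Differentiating once more and integrating by parts, using $WW'=N'(N+N'')$, we obtain
$$\frac{d^2}{d\tau^2}\Big|_{\tau=0}L(N_{\tau})=\int\frac{(\eta')^2-\eta^2-(N+N'')\zeta}{W^3}+3\int\frac{N(N+N'')\eta^2}{W^5}.$$
Here $N=N_0$, $\eta=\langle e,y\rangle b$ and $\zeta=\langle e,y\rangle^2d$, where $b$ and $d$ are the first and second derivatives of $\|\cdot\|_K$ at $y$ in the direction $\xi$. Summing over $e$ gives
$$\Delta s_K(\xi)=s_K(\xi)+\int\frac{(b')^2-(N+N'')d}{W^3}+3\int\frac{N(N+N'')}{W^3}\cdot\frac{b^2}{W^2}.$$
On ${\rm span}\{y',\xi\}$ the Hessian of $\|\cdot\|_K$ at $y$ has diagonal entries $N+N''$ and $d$, and off-diagonal entry $b'$. By convexity, $N+N''\gr 0$ and the first integral is non-positive. The gradient of $\|\cdot\|_K$ at $y$ has squared length $W^2+b^2\ls 1$, while $W\gr N\gr 1/R$. Thus $b^2/W^2\ls R^2-1$, and the lemma follows from \eqref{eq:euler}.
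\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:slicing}]
We may assume that $r=1$. Let $M=\max s_K$ and $\phi=M-s_K\gr 0$. We shall prove that
\begin{equation}\label{eq:deficit}
\frac{S(K)}{4\pi}+\|\phi\|_2^2\ls M^2.
\end{equation}
This implies the stated inequality. In the case of equality it forces $s_K$ to be constant, so that $K$ is a ball by Theorem~\ref{th:ball}. Balls clearly give equality.

Averaging $\|\cdot\|_K$ over rotations close to the identity preserves the hypotheses. By continuity, we may therefore assume that this norm is smooth. Lemma~\ref{lem:laplacian} with $R=13/10$ gives $\Delta s_K\ls(3R^2-2)R<4$.

Set $G(x,v)=\phi(x\times v)$. Then $TG=\phi$, and $\overline G=\Rad\phi$ is even. Theorem~\ref{th:index} applies to $F_K+G-M$. Since $\int_V(F_K+G)\,d\mu=M$, it shows that
\begin{equation}\label{eq:three}
Q(F_K)+2Q(F_K,G)+Q(G)\ls M^2.
\end{equation}
By \eqref{eq:mean}, $\Phi_1(t)=\sqrt{1+t^2}$. So $F_K(x,\cdot)$ is the support function of an ellipse with semi-axes $\rho_K$ and $\rho_K\sqrt{1+|p_K|^2}$. The area of this ellipse is $\pi Q_x(F_K)$, and \eqref{eq:area} gives $Q(F_K)=S(K)/4\pi$. Its radius of curvature $F_K+\Delta_vF_K$ is at least $\rho_K/\sqrt{1+|p_K|^2}$, which is at least $1$ by \eqref{eq:slope}. Hence
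$$Q(F_K,G)=\int_V(F_K+\Delta_vF_K)\,G\,d\mu\gr\int_{S^2}\phi\,d\sigma .$$
Finally, $|\nabla_vG|=|\langle\nabla\phi(x\times v),v\rangle|$, and therefore
$$Q(G)=\|\phi\|_2^2-\frac12\|\nabla\phi\|_2^2=\|\phi\|_2^2-\frac12\int_{S^2}\phi\,\Delta s_K\,d\sigma\gr\|\phi\|_2^2-2\int_{S^2}\phi\,d\sigma .$$
Substituting in \eqref{eq:three}, we obtain \eqref{eq:deficit}.
\end{proof}

\bigskip

\footnotesize
\medskip

\noindent {\bf Keywords:} Central sections, surface area, geometric tomography, characterization of the ball, Crofton formula, slicing inequality.

\smallskip

\noindent {\bf 2020 MSC:} Primary 52A20; Secondary 52A38, 52A40, 52A55, 53C65, 44A12.

\end{document}
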